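\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{defn}{Definition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{pro}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\theoremstyle{remark}
\newtheorem{exa}[defn]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Wf}{\mathfrak W}
\newcommand{\git}{/\!\!/}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ad}{\operatorname{ad}}

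\title{Mirror symmetry and semicontinuity of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Each eigenvalue of quantum multiplication by $c_1$ on a Fano manifold carries a spectrum, which is expected to be that of a singular fibre of the mirror. We show that it obeys the semicontinuity theorem of Varchenko and Steenbrink: a half-open unit interval contains no more spectral numbers than cohomological degrees. The inequality respects the weights of automorphisms. We prove it for the ambient cohomology of Fano zero loci in GIT quotients by reductive groups, and for their whole cohomology when the bundle is ample. The proof uses an integral $p$-adic Frobenius structure in place of the Hodge theory of a mirror. For an arbitrary Fano manifold, it reduces the inequality on even cohomology to the existence of such a structure.
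\end{abstract}

\section{Introduction}

The first form of the semicontinuity of the spectrum concerns a quasi-homogeneous polynomial $f$ with an isolated critical point, deformed by terms of lower weight. If $y_1,\dots,y_r$ are the singular points of one level set of the deformation, then
\begin{equation}\label{eq:classical}
\sum_i\#\big(\Sp(y_i)\cap(t-1,t]\big)\ \le\ \#\big(\Sp(f)\cap(t-1,t]\big)\qquad(t\in\RR).
\end{equation}
This is due to Varchenko \cite{Va} and Steenbrink \cite{St}. The proof applies Hodge theory to the polynomial $x_0^k+f$ and to the automorphism rotating $x_0$. Chiodo and Kalashnikov \cite{CK} met the same pair in Berglund--H\"ubsch mirror symmetry, and suggested that singularity theory should account for more of mirror symmetry. Here we prove \eqref{eq:classical} on the other side of the mirror, as a statement about Gromov--Witten invariants.

\medskip

Let $X$ be a Fano manifold of dimension $n$. Its cohomology ring, with $H^k$ in degree $k/2$, plays the role of the Jacobi ring of $f$. The small quantum product, which depends on a parameter $Q$, is a deformation by terms of lower degree. The eigenvalues $u$ of $c_1\star_Q$ are the critical values. The quantum connection has a formal summand for each $u$, which plays the role of a Brieskorn lattice. When this summand is regular with rational exponents, it defines a decreasing filtration $F^\alpha$ of the generalised eigenspace $H(u)$. The jumps of the filtration form the \emph{spectrum} $\Sp_u$ (Defn.~\ref{defn:spectrum}).

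For a hypersurface $W=0$ of index at least two, $\Sp_0$ is the list of degrees of the Landau--Ginzburg state space of $W$ (Example~\ref{exa:hyp}). In the Calabi--Yau case that list equals the list of cohomological degrees. This is the Landau--Ginzburg/Calabi--Yau correspondence \cite{CR}, on which \cite{CK} rests. Our first statement is the inequality which replaces it in the Fano case, and it requires no Landau--Ginzburg model. It applies to the \emph{Fano zero loci} of \S\ref{sect:zeroloci}. These are cut out by globally generated representation bundles in quotients $V\git G$, such as toric varieties, Grassmannians, flag varieties and quiver flag varieties.

\medskip\noindent
\textbf{Theorem A} (see Thm~\ref{thm:semi} and Cor.~\ref{cor:zeroloci}).
\textit{Let $X$ be a Fano zero locus. Let $H$ be its ambient cohomology, or its whole cohomology if the bundle is ample. For every $Q$, every eigenvalue $u$ and every $t\in\RR$, we have}
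\[
\#\big(\Sp_u\cap(t-1,t]\big)\ \le\sum_{t-1<k/2\le t}\dim\big(H\cap H^k(X)\big).
\]
\textit{If an automorphism $s$ of finite order preserves the ambient cohomology and commutes with $c_1\star_Q$, the inequality holds in each eigenspace of $s^*$.}

\medskip

The inequality is not a formal consequence of Poincar\'e duality, hard Lefschetz and the rationality of the exponents (Example~\ref{exa:formal}). The additional input is arithmetic. An \emph{integral Frobenius structure} (Defn.~\ref{defn:frob}) is a $p$-adic isomorphism between the quantum connection and its pullback under $z\mapsto-pz^p$, with a bound on its coefficients. It forces the filtration defined at $z=0$ to be transverse to the one defined by the degree.

\medskip\noindent
\textbf{Theorem B} (see Prop.~\ref{pro:regular}, Thm~\ref{thm:transverse} and Thm~\ref{thm:semi}).
\textit{Let $X$ be any Fano manifold, and let $H\subseteq H^{\mathrm{even}}(X)$ be an admissible subspace with integral Frobenius structures. Then $\Sp_u$ is defined for all $Q$ and $u$, and}
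\[
F^{>j}H(u)\cap H^{\le 2j}(X)=0\qquad(j\in\ZZ).
\]
\textit{Consequently the inequality of Theorem A holds for $H$.}

\medskip\noindent
\textbf{Theorem C} (see Thm~\ref{thm:frob}).
\textit{The ambient cohomology of a Fano zero locus has integral Frobenius structures.}

\medskip

We do not construct these structures for every Fano manifold, so outside the class of zero loci the inequality remains conditional. We do not treat big quantum parameters or twisted sectors.

The extreme intervals already carry information.

\medskip\noindent
\textbf{Corollary} (see Cor.~\ref{cor:width}).
\textit{In the situation of Theorem A, $\Sp_u$ is contained in $[0,n]$. Each of $[0,1)$ and $(n-1,n]$ contains at most one spectral number, counted with multiplicity.}

\subsection{Relation to previous work}

Katzarkov, Kontsevich and Pantev \cite{KKP} conjectured that the quantum connection underlies a noncommutative Hodge structure. Its formal summands have since become birational invariants \cite{KKPY}. For monotone symplectic manifolds, regularity of the summands and rationality of their exponents were proved by Pomerleano and Seidel \cite{PS}, given a smooth anticanonical divisor, and by Chen \cite{Ch} in general; see also \cite{PS2,Se}. These statements concern exponents modulo $\ZZ$, whereas the spectrum records their integer parts. That the width of the spectrum is at most $n$ is conjectured in \cite[Ch.~1 and 9]{CKK}, at generic points of big quantum cohomology. The Corollary is the corresponding bound for our varieties at small parameters.

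Bai, Pomerleano and Seidel \cite{BPS} conjectured that quantum connections of Fano manifolds have overconvergent Frobenius structures, governed by Morita's Gamma function. They proved this for toric Fano varieties and Grassmannians. The idea of looking for such structures is theirs, and Theorem C is an integral statement of the same kind. Its proof combines Dwork's exponential \cite{Dw}, the relation of that exponential to the Gamma function \cite{Bo}, and Givental's graph spaces \cite{Gi}. Proposition~\ref{pro:regular} follows Katz \cite{Katz}, as in \cite{Ch}. The principle that Frobenius controls a Hodge filtration goes back to Mazur \cite{Maz}.

When $G$ is a torus, the quantum connection has a Hodge-theoretic mirror description \cite{RS}, and one can instead approach Theorem A through classical semicontinuity; compare \cite{NS}. The new points here are Theorem B and the case of non-abelian $G$.

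\subsection{Structure of the paper}
Section~\ref{sect:term} fixes conventions. Section~\ref{sect:setup} defines the spectrum and the zero loci. Section~\ref{sect:frob} proves Theorem C. Section~\ref{sect:zero} contains the main argument, which carries Frobenius from $z=\infty$ to $z=0$. Section~\ref{sect:geom} deduces semicontinuity and gives two examples.

\section{Terminology}\label{sect:term}

\subsection{Conventions}
Varieties are complex, smooth, projective and connected. A connection in the variable $z$ is given by its operator along $z\partial_z$. A formal connection is \emph{regular} if it is isomorphic to $z\partial_z+C$ for a constant matrix $C$; its \emph{exponents} are the eigenvalues of $C$ modulo $\ZZ$. The letter $p$ denotes an odd prime, and $|p|=1/p$. Discs and annuli are rigid analytic spaces over $\CC_p$.

\subsection{Notation}
\begin{tabular}{ll}
$D$ & is the operator equal to $k/2$ on $H^k(X)$.\\
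$H_j,\ H_{\le j}$ & are the parts of a graded subspace $H$ where $D=j$ and $D\le j$.\\
$\Ocal$ & is the ring $W(\overline\FF_p)\subset\CC_p$.\\
$[s]_m$ & is $\prod_{k\le m}(s+kz)\big/\prod_{k\le0}(s+kz)$, for $m\in\ZZ$.
\end{tabular}

\medskip\noindent
A homogeneous rational basis of $H$ is fixed. It defines the lattices $H_R$ and the maximum norms on vectors and matrices. Extensions of scalars are usually left implicit.

\section{Setup}\label{sect:setup}

\subsection{Quantum connections}
Let $X$ be a Fano manifold of dimension $n$. We record degrees of curves by a homomorphism from $H_2(X;\ZZ)$ to a lattice $\Lambda$, through which $c_1=c_1(X)$ factors. For $Q\in\Hom(\Lambda,\GG_m)$, small quantum multiplication by $c_1$ is a finite sum $U=\sum_\beta Q^\beta U_\beta$. The operators $U_\beta$ are rational and self-adjoint for the Poincar\'e pairing, and $[D,U_\beta]=(1-c_1\cdot\beta)U_\beta$.

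A graded subspace $H\subseteq H^{\mathrm{even}}(X;\QQ)$ is \emph{admissible} if it is stable under all $U_\beta$ and the pairing is non-degenerate on it. Since $X$ is Fano,
\begin{equation}\label{eq:fano}
U(H_{\le j-1})\subseteq H_{\le j}.
\end{equation}
The quantum connection is
\[
\nabla=z\partial_z+D-U/z .
\]
Put $x=1/z$ and $U_Q(x)=\sum_\beta Q^\beta x^{c_1\cdot\beta}U_\beta$. Then
\begin{equation}\label{eq:xframe}
z^D\,\nabla\,z^{-D}=-\big(x\partial_x+U_Q(x)\big).
\end{equation}

Fix a complex value of $Q$, and let $H(u)$ be the generalised eigenspaces of $U$. The formal splitting lemma gives a series $P=1+P_1z+\cdots$ such that each $\Bcal_u=P\cdot H(u)[[z]]$ is stable under $z\nabla$. The recursion for $P$ only inverts $\ad U$ on off-diagonal blocks. Hence all $P_k$ are defined over a single finitely generated subring of $\CC$. There is no nonzero horizontal map between summands with different $u$.

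\begin{defn}[spectrum]\label{defn:spectrum}
Suppose that $(\Bcal_u[z^{-1}],\nabla+u/z)$ is isomorphic to $z\partial_z+C_u$, where $C_u$ has rational eigenvalues. If $w$ is a generalised eigenvector of $C_u$ with eigenvalue $\lambda$, we say that $z^kw$ has order $k+\lambda$. Let $\Vcal^\alpha$ consist of the series whose terms have order at least $\alpha$. Let $F^\alpha H(u)$ be the image of $\Vcal^\alpha\cap\Bcal_u$ in $\Bcal_u/z\Bcal_u=H(u)$. The spectrum $\Sp_u$ contains $\alpha$ with multiplicity $\dim F^\alpha/F^{>\alpha}$.
\end{defn}

This is the usual $V$-filtration. It is preserved by horizontal maps, and it commutes with extension of the field of constants.

\begin{lem}\label{lem:formal}
We have $(U-u)F^\alpha\subseteq F^{\alpha+1}$. The orthogonal of $F^\alpha$ in $H(u)$ is $F^{>n-\alpha}$.
\end{lem}
\begin{proof}
The operator $z\nabla+u$ preserves $\Bcal_u$, maps $\Vcal^\alpha$ to $\Vcal^{\alpha+1}$, and induces $u-U$ on $H(u)$. This gives the first claim.

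The pairing $S(a,b)=\langle a(-z),b(z)\rangle$ satisfies
\[
(z\partial_z+n)S(a,b)=S(\nabla a,b)+S(a,\nabla b).
\]
So the lattices $\Bcal_u$ are mutually orthogonal and self-dual. Terms of orders $\alpha$ and $\alpha'$ pair to a multiple of $z^{\alpha+\alpha'-n}$, and to zero if this exponent is not an integer. Thus the dual lattice of $\Vcal^\alpha$ is $\Vcal^{>n-1-\alpha}$. For $L=(\Vcal^\alpha\cap\Bcal_u)+z\Bcal_u$ we obtain
\[
zL^\vee=(\Vcal^{>n-\alpha}+z\Bcal_u)\cap\Bcal_u=(\Vcal^{>n-\alpha}\cap\Bcal_u)+z\Bcal_u .
\]
The orthogonal of $L/z\Bcal_u$ is $zL^\vee/z\Bcal_u$, which gives the second claim.
\end{proof}

\subsection{Fano zero loci}\label{sect:zeroloci}
Let $G$ be a connected reductive group with maximal torus $T$ and Weyl group $\Wf$. Let $V$ and $E$ be representations of $G$. We denote their weights, listed with multiplicity, by $\rho$ and $\delta$, and we put $\theta=\sum\rho-\sum\delta$. Stability is taken with respect to the character $\theta$. Let $\Eff$ be the set of cocharacters $d$ of $T$ for which the weight spaces with $\rho\cdot d\ge0$ span a subspace containing a $T$-stable point. We make three assumptions.
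\begin{enumerate}
\item We have $\CC[V]^T=\CC$. For both $G$ and $T$, semistable points are stable and have trivial stabiliser, and the unstable locus has codimension at least two.
\item Some torus acting linearly on $V$ and commuting with $G$ has finitely many fixed points on $Y=V\git G$.
\item The vector bundle defined by $E$ on $Y$ is globally generated, and $\delta\cdot d\ge0$ for all $\delta$ and all $d\in\Eff$.
\end{enumerate}
A \emph{Fano zero locus} is the zero locus $X\subseteq Y$, assumed nonempty and connected, of a transverse section of this bundle. Its first Chern class is the ample class $\theta$. Complete intersections of nef divisors in smooth toric varieties are of this form, and so are quiver flag zero loci \cite{Ka}, whenever $-K_Y-\det E$ is ample on $Y$.

We take for $\Lambda$ the dual of the character lattice of $G$. The \emph{ambient cohomology} $H$ is the image of $H^*(Y;\QQ)$. The universal zero locus is a projective bundle over $Y$. By Deligne's invariant cycle and semisimplicity theorems \cite{De}, $H$ is therefore the monodromy-invariant part of $H^*(X;\QQ)$, and the pairing is non-degenerate on it. By deformation invariance it is closed under the quantum product. So $H$ is admissible.

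The set $\Eff$ consists of the lattice points in a finite union of simplicial cones, each dual to a cone with $\theta$ in its interior. Hence $pd\in\Eff$ if and only if $d\in\Eff$, and $\|d\|=O(\theta\cdot d)$ on $\Eff$.

\section{Frobenius structures}\label{sect:frob}

\begin{defn}\label{defn:frob}
An admissible subspace $H$ \emph{has integral Frobenius structures} if there is a constant $C\ge3$ with the following property. For all large $p$ and all $Q,Q'\in\Hom(\Lambda,\Ocal^\times)$ with $Q'\equiv Q^p \bmod p$, there is a series $\Phi=\sum_{j\ge0}\Phi_jx^j$ with coefficients in $\End(H)\otimes\Ocal[1/p]$ such that
\begin{equation}\label{eq:frob}
x\partial_x\Phi+U_Q(x)\,\Phi=\Phi\;U_{Q'}(-x^p),\qquad\Phi_0\in\GL(H_\Ocal),\qquad|\Phi_j|\le p^{Cj/p^2}.
\end{equation}
\end{defn}

The case of rank one is Dwork's exponential.

\begin{lem}\label{lem:dwork}
Let $a,a'\in\Ocal$ satisfy $a'\equiv a^p\bmod p$. The coefficient of $x^k$ in $\exp(ax+a'x^p/p)$ has norm at most $p^{3k/p^2}$.
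\end{lem}
\begin{proof}
The series is the Artin--Hasse exponential of $ax$, which is integral, multiplied by $\exp((a'-a^p)x^p/p)$ and by $\prod_{j\ge2}\exp(-(ax)^{p^j}/p^j)$. For $|x|\le p^{-3/p^2}$, the arguments of these exponentials have valuation at least $3/p$ and $3p^{j-2}-j$. These numbers exceed $1/(p-1)$ and tend to infinity with $j$. So the product converges and is bounded by $1$ on that disc.
\end{proof}

For the rest of this section, $X$ is a Fano zero locus and $H$ is its ambient cohomology.

\subsection{The mirror theorem with insertions}
Let $S$ be the symmetric algebra over $\ZZ$ of the characters of $T$. We write its elements as polynomials $f(\lambda)$. Let $\Delta$ be the product of the positive roots and $\sigma$ their sum. By \cite{ES,Ma}, the ring $S^\Wf\otimes\QQ$ surjects onto $H^*(Y;\QQ)$, and multiplication by $\Delta$ identifies $H^*(Y;\QQ)$ with the anti-invariant part of $H^*(V\git T;\QQ)$. Moreover
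\begin{equation}\label{eq:martin}
\int_Xf=\pm\frac1{|\Wf|}\int_{V\git T}f\,\Delta^2\prod_\delta\delta .
\end{equation}
For $f\in S^\Wf$, define an $H^*(Y)$-valued series $I_f$ by
\begin{equation}\label{eq:I}
\Delta(\lambda)\,I_f(Q,z)=\sum_{d\in\Eff}(-1)^{\sigma\cdot d}\,Q^d\,I_{f,d}(z),\qquad
I_{f,d}(z)=(\Delta f)(\lambda+dz)\,\frac{\prod_\delta[\delta]_{\delta\cdot d}}{\prod_\rho[\rho]_{\rho\cdot d}},
\end{equation}
and restrict it to $X$. We give $z$ degree $1$ and $Q^d$ degree $\theta\cdot d$. By homogeneity, $I_1=1+c(Q)/z+O(z^{-2})$, where $c(Q)$ is a rational combination of monomials $Q^d$ of degree $1$.

Let $M(Q,z)\in\End(H)[z^{-1}][[Q]]$ be Givental's inverse fundamental solution. It equals the identity at $Q=0$ and satisfies
\begin{equation}\label{eq:M}
(z\partial_{c_1}+c_1)M=MU,\qquad\langle M(z)a,M(-z)b\rangle=\langle a,b\rangle,
\end{equation}
where $\partial_{c_1}Q^\beta=(c_1\cdot\beta)Q^\beta$.

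\begin{thm}[Ciocan-Fontanine--Kim \cite{CFK1,CFK2}, Webb \cite{We}]\label{thm:mirror}
For homogeneous $f\in S^\Wf$, we have
\[
I_f=e^{c(Q)/z}M\,\kappa_f,
\]
where $\kappa_f\in H[z,Q]$ is homogeneous of degree $\deg f$ and equals $f|_X$ at $Q=0$.
\end{thm}

To match this with the references, note that the big $I$-function lies on Givental's cone and that \eqref{eq:I} is its derivative at the origin in the direction $f$. So $I_f$ lies in the tangent space at the point with parameter $c(Q)\cdot1$, which is $e^{c(Q)/z}M\cdot H[z][[Q]]$. The passage from the twisted theory of $Y$ to that of $X$ is \cite{KiKP}. Homogeneity makes $\kappa_f$ a polynomial. We extend $f\mapsto\kappa_f$ linearly.

Choose homogeneous $f_1,\dots,f_m\in S^\Wf$ which restrict to a basis of $H$, and use this basis from now on. Let $K$ be the matrix with columns $\kappa_{f_a}$. By homogeneity, $K$ is unipotent and triangular, and $K_{ba}$ involves only those $Q^\beta$ with
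\begin{equation}\label{eq:K}
c_1\cdot\beta\le\deg f_a-\deg f_b .
\end{equation}

\begin{lem}\label{lem:integral}
There is an integer $N$ such that $\kappa_f\in H_{\ZZ[1/N]}[z,Q]$ for all $f\in S^\Wf$.
\end{lem}
\begin{proof}
For a cocharacter $e$, consider the representation of $T$ with coordinates $v_{\rho,k}$ of weight $\rho$, for $0\le k\le\rho\cdot e$. Its quotient $P_e$ is Givental's toric graph space \cite{Gi}. It is a smooth projective variety if $e\in\Eff$, and it is empty otherwise. Let $\CC^\times$ act so that the coordinate divisors have equivariant classes $\rho-kz$.

The fixed components correspond to decompositions $e=d+d'$ in $\Eff$. Such a component is the locus in $V\git T$ where $v_\rho=0$ unless $\rho\cdot d\ge0$ and $\rho\cdot d'\ge0$, and on it $\lambda$ restricts to $\lambda+dz$. If this locus is empty, then $I_{f,d}(z)I_{g,d'}(-z)=0$. For all integers $a,b$ we have
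\[
s\cdot[s]_a\cdot[s]_b\big|_{z\mapsto-z}=\prod_{l\le a}(s+lz)\Big/\prod_{l<-b}(s+lz).
\]
Applying this to each weight, the localisation formula gives, for $f,g\in S^\Wf$,
\begin{multline*}
\sum_{d+d'=e}\int_{V\git T}I_{f,d}(z)\,I_{g,d'}(-z)\prod_\delta\delta\\
=\int_{P_e}(\Delta f)(\lambda)\,(\Delta g)(\lambda-ez)\prod_\delta\prod_{k=0}^{\delta\cdot e}(\delta-kz)\prod_\rho\prod_{\rho\cdot e<k<0}(\rho-kz).
\end{multline*}
The right-hand side is the integral of an integral equivariant class on a manifold, so it lies in $\ZZ[z]$. By \eqref{eq:martin} and \eqref{eq:M},
\[
\langle\kappa_f(z),\kappa_g(-z)\rangle=\langle I_f(z),I_g(-z)\rangle\in|\Wf|^{-1}\,\ZZ[z,Q].
\]
Now take $g=f_1,\dots,f_m$. It suffices to choose $N$ divisible by $|\Wf|$, by the denominators of $K$, and by those of the inverse of the matrix $(\langle f_a,f_b\rangle)$.
\end{proof}

\subsection{The Gamma insertion}
We now set $z=1$. For $c\in1+p\Ocal$, write $\exp(-y-cy^p/p)=\sum_kb_ky^k$ and put
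\[
\gamma_c(s)=\sum_{k\ge0}b_k\,s(s-1)\cdots(s-k+1).
\]
On a disc $|s-l|\le|p|$ with $l\in\ZZ$, the $k$th falling factorial has norm at most $p^{-\lfloor k/p\rfloor}$. By Lemma~\ref{lem:dwork}, $\gamma_c$ is analytic on each such disc.

For an integer $l\ge0$, the number $\gamma_c(l)/l!$ is the coefficient of $y^l$ in $\exp(-cy^p/p)$. An analytic function on a closed disc is determined by infinitely many of its values. So $\gamma_c$ vanishes identically on the discs with $p\nmid l$, and on the disc about $0$ it satisfies
\[
\gamma_c(0)=1,\qquad\gamma_c(s+p)=-c\,(s+1)\cdots(s+p-1)\,\gamma_c(s).
\]
Induction in both directions gives, for all $l\in\ZZ$,
\begin{equation}\label{eq:gamma}
\begin{aligned}
\gamma_1(s+pl)\big/[s]_{pl}&=\gamma_1(s)\,(-p)^{-l}\big/[s/p]_l,\\
\gamma_1(-s-pl)\,[s]_{pl}&=\gamma_1(-s)\,(-p)^{l}\,[s/p]_l,\\
\gamma_c(s+pl)\,\gamma_1(-s-pl)&=c^l\,\gamma_c(s)\,\gamma_1(-s).
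\end{aligned}
\end{equation}

\begin{lem}\label{lem:interp}
Let $J\ge0$ and $\nu\ge1$ be integers, and put $a=\nu(2J/p+1)$. There is a polynomial over $\Ocal[1/p]$, with coefficients of norm at most $p^{3a/p}$, which agrees with $\gamma_c$ modulo $(s-l)^\nu$ for every integer $l\in[-J,J]$.
\end{lem}
\begin{proof}
The ring $\Ocal[s]/\prod_l(s-l)^\nu$ is a product of local rings, one for each class modulo $p$ that occurs. Each has the form $\Ocal[t]/\prod_{i=1}^{a'}(t-pt_i)$ with $t_i\in\ZZ$ and $a'\le a$. There $t/p$ is integral of degree at most $a'$, so $(p,t)^h\subseteq(p^{h-a'+1})$ for $h\ge a'$.

The $k$th falling factorial lies in $(p,t)^{\lfloor k/p\rfloor}$. Its remainder modulo $\prod_l(s-l)^\nu$ therefore has norm at most $\min(1,p^{a-k/p})$. After multiplication by $b_k$, these remainders tend to zero and have norm at most $p^{3a/p}$. Their sum is the required polynomial.
\end{proof}

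\begin{thm}\label{thm:frob}
The ambient cohomology of a Fano zero locus has integral Frobenius structures.
\end{thm}
\begin{proof}
Let $\chi_i$ be a basis of the characters of $G$. Write $Q^d=\prod_iq_i^{\chi_i\cdot d}$, and similarly for $Q'$. Put $c_i=q_i'/q_i^p\in1+p\Ocal$, and consider the $\Wf$-invariant function
\[
\Gamma(\lambda)=\prod_\rho\gamma_1(\rho)\prod_\delta\gamma_1(-\delta)\prod_i\gamma_{c_i}(\chi_i)\,\gamma_1(-\chi_i).
\]
At $z=1$, formula \eqref{eq:I} uses only finite jets of $f$ at lattice points. So $I_{\Gamma f}$ is defined. The Taylor series of $\Gamma$ at $0$ defines an ambient class $\widehat\Gamma=1+\cdots$.

The weights $\rho$ generate the character lattice of $T$. Hence only the terms $d=pe$ contribute to $I_{\Gamma f}$. We apply \eqref{eq:gamma} to these terms, noting that the substitution $\lambda\mapsto\lambda/p$ acts on cohomology as $p^{-D}$. With $x'=-x^p/p$, we obtain for homogeneous $f$
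\begin{equation}\label{eq:key}
I_{\Gamma f}(Qx^{c_1},1)=p^{\deg f}\;\widehat\Gamma\;p^{-D}\,I_f(Q'x'^{\,c_1},1).
\end{equation}
Here $Qx^{c_1}$ denotes the character $\beta\mapsto Q^\beta x^{c_1\cdot\beta}$.

Put $M_Q(x)=e^{c(Q)x}M(Qx^{c_1},1)$, and define
\[
\Theta=M_Q(x)^{-1}\;\widehat\Gamma\;p^{-D}M_{Q'}(x')\,p^D,\qquad K'=p^{-D}K(Q'x'^{\,c_1},1)\,p^D .
\]
We have $p\cdot p^{-D}U_{Q'}(x')\,p^D=U_{Q'}(-x^p)$, and $\widehat\Gamma$ commutes with $c_1$. So \eqref{eq:M} gives
\begin{equation}\label{eq:Theta}
x\partial_x\Theta+\big(U_Q(x)+c(Q)x\big)\Theta=\Theta\,\big(U_{Q'}(-x^p)-c(Q')x^p\big).
\end{equation}
By \eqref{eq:K}, for large $p$ the matrix $K'$ is unipotent with entries in $\Ocal[x]$. By \eqref{eq:key} and Theorem~\ref{thm:mirror}, the columns of $\Theta K'$ are $M_Q(x)^{-1}I_{\Gamma f_a}$.

We estimate the coefficient of $x^j$ in these columns. It involves only the $d\in\Eff$ with $\theta\cdot d\le j$. On them, all the characters occurring in $\Gamma$ take values in an interval $[-J,J]$ with $J=O(j)$. It also involves only jets of order less than $\nu=\dim V+1$. So we may replace each factor of $\Gamma$ by the polynomial of Lemma~\ref{lem:interp}. This produces an element of $S^\Wf\otimes\Ocal[1/p]$, to which Lemma~\ref{lem:integral} applies. The coefficient therefore has norm at most $p^{C_1/p+C_1j/p^2}$, with $C_1$ independent of $p$ and $j$.

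Nonzero norms on $\Ocal[1/p]$ are integer powers of $p$. For $p>2C_1$ the bound thus improves to $p^{2C_1j/p^2}$. Since $K'^{-1}$ is integral, the coefficients of $\Theta$ satisfy the same bound. In particular $\Theta(0)=\widehat\Gamma$ is integral, and it is unipotent.

Finally $c(Q')\equiv c(Q)^p\bmod p$ for large $p$. By \eqref{eq:Theta} and Lemma~\ref{lem:dwork}, the series
\[
\Phi=\exp\big(c(Q)x+c(Q')x^p/p\big)\,\Theta
\]
satisfies \eqref{eq:frob}.
\end{proof}

\section{From infinity to zero}\label{sect:zero}

In this section $X$ is any Fano manifold, and $H$ is an admissible subspace of dimension $m$ with integral Frobenius structures. We fix a complex value of $Q$. Let $R\subset\CC$ be a finitely generated ring over which $Q^{\pm1}$, the $U_\beta$, the eigenvalues $u$, the decomposition into the $H(u)$ and the series $P$ are defined. We assume that differences of distinct eigenvalues are invertible in $R$. We will enlarge $R$ by finitely many elements when needed.

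\subsection{Regularity}

\begin{pro}\label{pro:regular}
Each $(\Bcal_u[z^{-1}],\nabla+u/z)$ is regular, with rational exponents.
\end{pro}
\begin{proof}
Reduce modulo a maximal ideal of $R$ of large residue characteristic $p$. Lift the reduction of $Q$ to $\Ocal$, and let $Q'$ be the $p$th power of the lift. The coefficients $\Phi_j$ with $j<L=\lceil p^2/C\rceil$ are integral. Modulo $(p,x^L)$, they identify the connection \eqref{eq:xframe} with $z\partial_z-U_{Q^p}(-x^p)$.

The matrix $U_{Q^p}(-x^p)$ commutes with $z\partial_z$ in characteristic $p$, and its eigenvalues are the $-u^px^p$. So the $p$-curvature $\psi=\nabla^p-\nabla$ has characteristic polynomial
\[
\prod_u(y+u^px^p)^{\dim H(u)}
\]
modulo $x^L$. The entries of $\psi$ are polynomials in $x$ of degree at most $p$, and $pm<L$. So the congruence is an equality.

On $\Bcal_u$, the matrix $z^p\psi+u^p$ is thus a power series in $z$ with constant eigenvalues. Its value at $z=0$ is $(u-U)^p$, which is nilpotent. Hence $\nabla+u/z$ has nilpotent $p$-curvature.

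We conclude by Katz's argument \cite[\S\S11--13]{Katz}. Suppose the connection is irregular. After a ramification $z=w^e$ and a gauge transformation by a Laurent polynomial, it becomes $w\partial_w+w^{-k}A(w)$, with $k>0$ and $A(0)$ not nilpotent. Enlarge $R$ so that this holds over $R$. The $p$-curvature then has leading term $w^{-kp}A(0)^p$, a contradiction.

So we can reach the form $z\partial_z+A(z)$ with $A$ a power series. Then $A(0)^p-A(0)$ is nilpotent modulo every maximal ideal of large characteristic. The eigenvalues of $A(0)$ therefore reduce into the prime field at all these ideals. By Chebotarev's theorem they are rational.
\end{proof}

In particular $\Sp_u$ is defined.

\subsection{Filling in the disc}

The series $\Phi$ is only known to converge outside a disc in the $z$-line of radius slightly larger than $1$. The following lemma lets us cross that disc.

\begin{lem}\label{lem:extend}
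Let $\mathcal M$ be a vector bundle on a closed disc $|z|\le r$. Suppose that it has a meromorphic connection whose only pole is at $0$, and that the connection is formally regular there. Let $B$ be a constant matrix, and let $\Psi$ be a horizontal isomorphism from $z\partial_z+B$ to $\mathcal M$ over an annulus $r'\le|z|\le r$. Then $\Psi$ extends to the disc, with at most a pole at $0$.
\end{lem}
\begin{proof}
Use $\Psi$ to glue $\mathcal M$ to the trivial bundle with connection $z\partial_z+B$ on the disc $|z|\ge r'$ about $\infty$. By rigid GAGA the result is an algebraic bundle on $\PP^1$ with a rational connection. Its only singularities are $0$ and $\infty$, and both are regular. Over $\GG_m$, such a connection has an algebraic basis in which it reads $z\partial_z+B'$ with $B'$ constant.

In this basis, write $\Psi=\sum_{k\in\ZZ}\Psi_kz^k$. Horizontality means $(k+B')\Psi_k=\Psi_kB$. This forces $\Psi_k=0$ for all but finitely many $k$.
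\end{proof}

\subsection{Transversality}

\begin{thm}\label{thm:transverse}
For every eigenvalue $u$ and every integer $j$, we have $F^{>j}H(u)\cap H_{\le j}=0$.
\end{thm}
\begin{proof}
Let $v\in F^\alpha H(u)$ be nonzero, and let $i$ be the largest degree in which $v$ has a nonzero component. We must show that $i\ge\alpha$.

Lift $v$ to $\tilde v\in\Vcal^\alpha\cap\Bcal_u$. Since $\Vcal^\alpha$ contains $z^k\Bcal_u$ for large $k$, we may assume that $P^{-1}\tilde v$ is a polynomial. For each eigenvalue $u'$, choose a gauge transformation by a Laurent polynomial which brings $(\Bcal_{u'}[z^{-1}],\nabla+u'/z)$ to the form $z\partial_z+A(z)$, where $C_{u'}=A(0)$ has eigenvalues in $[0,1)\cap\QQ$.

Enlarge $R$ so that these transformations, their inverses, these eigenvalues and $\tilde v$ are defined over $R$. Also invert one nonzero coordinate of the degree-$i$ component of $v$. By Cassels' theorem \cite{Ca}, $R$ embeds in $\ZZ_p$ for infinitely many $p$. Fix such an embedding with $p$ large. Since $Q\equiv Q^p\bmod p$, we may take $Q'=Q$ in \eqref{eq:frob}. Put
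\[
\phi(z)=-pz^p,\qquad r'=p^{2C/p^2},\qquad r=p^{3C/p^2},\qquad\mathbb A=\{r'\le|z|\le r\}.
\]
Note that $r^p$ tends to $1$ as $p$ grows.

\smallskip
\emph{Step 1: the normal form near zero.}
The series $Y=1+\sum_kY_kz^k$ which transforms $z\partial_z+C_{u'}$ into $z\partial_z+A(z)$ is given by
\[
(k+\ad C_{u'})Y_k=-\sum_{l\ge1}A_lY_{k-l}.
\]
By Cramer's rule, $|Y_k|\le\prod_{l=1}^k\prod_\lambda|l+\lambda|^{-1}$. Here $\lambda$ runs over the eigenvalues of $\ad C_{u'}$, which are $p$-integral rational numbers in $(-1,1)$. This bound is at most $p^{m^2k/(p-1)}$ times a polynomial in $k$. The same argument applies to $Y^{-1}$.

For large $p$, the formal isomorphism
\[
\Upsilon\colon\bigoplus_{u'}\big(z\partial_z+C_{u'}-u'/z\big)\longrightarrow\nabla
\]
and its inverse therefore converge for $0<|z|\le p^{-1/2}$. The map $\phi$ sends the punctured disc $0<|z|\le r$ into this region.

\smallskip
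\emph{Step 2: the normal form on $\mathbb A$.}
The pullback $\phi^*\nabla$ is $z\partial_z+pD+U/z^p$. Conjugation by $(-z^p)^D$ turns it into $-(x\partial_x+U_Q(-x^p))$. By \eqref{eq:xframe} and \eqref{eq:frob}, the matrix
\[
\widetilde\Phi=z^{-D}\,\Phi(1/z)\,(-z^p)^D
\]
is a horizontal map from $\phi^*\nabla$ to $\nabla$. On $\mathbb A$ we have $|\Phi(1/z)-\Phi_0|<1$. So $\Phi(1/z)$ is invertible there and preserves norms.

By Lemma~\ref{lem:dwork}, the function $\eta_{u'}=\exp(u'/z+u'/(pz^p))$ is a unit of norm $1$ on $\mathbb A$. Multiplication by it is a horizontal map from $z\partial_z-u'/z$ to $z\partial_z+u'/z^p$. We obtain a horizontal isomorphism over $\mathbb A$:
\[
\Psi=\widetilde\Phi\circ\phi^*\Upsilon\circ\bigoplus_{u'}\eta_{u'}\colon\quad\bigoplus_{u'}\big(z\partial_z+pC_{u'}-u'/z\big)\longrightarrow\nabla .
\]
Let $\Pi$ be the resulting projector onto the summand indexed by $u$.

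\smallskip
\emph{Step 3: $\Pi$ extends to the disc $|z|\le r$.}
Consider the bounded operator $\tau=z\nabla$ on the Banach space of sections over $\mathbb A$. On the summand indexed by $u'$ we have
\[
(\tau+u')^p=z^p\prod_{l=0}^{p-1}(z\partial_z+pC_{u'}+l).
\]
On each monomial $z^kw$ the product vanishes modulo $p$. So this operator has norm at most $r^p/p<1$, and $\tau+u'$ is topologically nilpotent on that summand.

Choose $e\in\ZZ_p[y]$ with $e(-u)=1$ and $e(-u')=0$ for $u'\ne u$. Then $\Pi=\lim_ke(\tau)^{p^k}$. The sections which are holomorphic on $|z|\le r$ form a closed subspace. It is stable under $\tau$, hence under $\Pi$. Thus the matrix of $\Pi$ is holomorphic on the disc.

Its value at $0$ is $\lim_ke(-U)^{p^k}$, the projector onto $H(u)$. Since $\Pi$ is horizontal, its image is a bundle on the disc whose completion at $0$ is $\Bcal_u$.

\smallskip
\emph{Step 4: order of vanishing.}
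Apply Lemma~\ref{lem:extend} to this bundle, with the connection $\nabla+u/z$. The component $\Psi_u$ of $\Psi$ extends to the disc, with at most a pole at $0$. Its Laurent series is horizontal, so it preserves the $V$-filtrations.

Put $w=\Upsilon^{-1}\tilde v$ and $g=\Psi_u(\phi^*w)$. By Step 1, $g$ is holomorphic for $0<|z|\le r$ and meromorphic at $0$. Pullback by $\phi$ multiplies orders by $p$, so $g\in\Vcal^{p\alpha}$.

The lattices $\Vcal^0$ and $\Bcal_u$ are commensurable and do not depend on $p$. So there is a constant $C'$, independent of $p$, such that the Laurent series $z^Dg$ has no term of degree less than $p\alpha-C'$.

\smallskip
\emph{Step 5: growth.}
On $\mathbb A$ we have
\[
z^Dg=\eta_u\,\Phi(1/z)\,(-z^p)^D\,\tilde v(-pz^p).
\]
The series $\tilde v$ has integral coefficients, so $|\tilde v(-pz^p)-v|\le r^p/p$. For large $p$ we have $r^{p(n+1)}<p$. The vector $v$ is integral, and its top component has norm $1$. Hence
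\[
|z^Dg|=|z|^{pi}\qquad\text{on }\mathbb A .
\]
By Step 4 and the maximum principle, the function $\varrho\mapsto\varrho^{\,C'-p\alpha}\sup_{|z|=\varrho}|z^Dg|$ is non-decreasing. Comparing $\varrho=r'$ with $\varrho=r$ gives $pi\ge p\alpha-C'$. This holds for infinitely many $p$, so $i\ge\alpha$.
\end{proof}

\section{Geometric semicontinuity}\label{sect:geom}

\begin{thm}[semicontinuity]\label{thm:semi}
Let $X$ be a Fano manifold, and let $H$ be an admissible subspace with integral Frobenius structures. For all $Q$, $u$ and $t\in\RR$,
\[
\#\big(\Sp_u\cap(t-1,t]\big)\le\dim H_{\lfloor t\rfloor}.
\]
More precisely, suppose that a finite group acts on $H$ and commutes with $D$ and $U$. Then $F^{>t-1}H(u)/F^{>t}H(u)$ is isomorphic to a subrepresentation of $H_{\lfloor t\rfloor}$.
\end{thm}
\begin{proof}
Put $j=\lfloor t\rfloor$. Projection along the other generalised eigenspaces gives a map
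\[
\pi_t\colon H_{\le j}\longrightarrow H(u)/F^{>t}.
\]
The orthogonal of $H_{\le j}$ in $H$ is $H_{\le n-j-1}$. So by Lemma~\ref{lem:formal}, the transpose of $\pi_t$ is the natural map
\[
F^{n-t}H(u)\longrightarrow H/H_{\le n-j-1}.
\]
Since $n-t>n-j-1$, Theorem~\ref{thm:transverse} shows that the transpose is injective. Hence $\pi_t$ is surjective.

Let $N_t=\ker\pi_t$. By \eqref{eq:fano} and Lemma~\ref{lem:formal}, $U-u$ maps $N_{t-1}$ to $N_t$. An element of the kernel of this map lies in $H(u)$, hence in $F^{>t-1}H(u)\cap H_{\le j-1}$. Since $t-1\ge j-1$, it vanishes by Theorem~\ref{thm:transverse}. So $N_{t-1}$ embeds in $N_t$.

All these maps are equivariant. In the representation ring we get
\[
[H_j]-[F^{>t-1}/F^{>t}]=[N_t]-[N_{t-1}],
\]
and the right-hand side is the class of a representation.
\end{proof}

Definition~\ref{defn:spectrum} applies without change to odd cohomology, where $D$ takes half-integer values.

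\begin{cor}\label{cor:zeroloci}
Theorem A holds.
\end{cor}
\begin{proof}
For the ambient cohomology $H$, combine Theorems~\ref{thm:frob} and~\ref{thm:semi}.

Suppose that the bundle is ample. By Sommese's Lefschetz theorem \cite[\S7.1]{La} and duality, the orthogonal $H^\perp$ is contained in $H^n(X)$. It is stable under quantum multiplication by ambient classes, so the connection splits as a direct sum. It is enough to show that $U$ is semisimple on $H^\perp$. Indeed, every spectral number of $H^\perp$ then equals $n/2$, and the inequality for this summand is clear.

For degree reasons $H^\perp$ is primitive, and only the $U_\beta$ with $c_1\cdot\beta=1$ act nontrivially on it. They are self-adjoint rational endomorphisms of this Hodge structure, hence Hermitian for the Hodge metric. By the divisor equation, the logarithmic derivatives of $U|_{H^\perp}$ in $Q$ are quantum multiplications by divisors. So they commute with $U|_{H^\perp}$.

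Take a connected open set of positive real $Q$ on which the number of eigenvalues of $U|_{H^\perp}$ is constant. There each eigenprojector $\pi$ commutes with $d\pi$. Differentiating $\pi^2=\pi$ then gives $d\pi=0$. The monomials $Q^\beta$ are linearly independent on this set, so the $U_\beta$ are simultaneously diagonalisable on $H^\perp$. Thus $U|_{H^\perp}$ is semisimple for every $Q$.
\end{proof}

\begin{cor}\label{cor:width}
In the situation of Theorem A, $\Sp_u\subset[0,n]$. Each of $[0,1)$ and $(n-1,n]$ contains at most one spectral number, counted with multiplicity.
\end{cor}
\begin{proof}
Taking $t<0$ shows that no spectral number is negative. Taking $t$ slightly less than $1$ gives the bound on $[0,1)$, because $b_0(X)=1$ and $b_1(X)=0$. The spectrum is symmetric about $n/2$ by Lemma~\ref{lem:formal}.
\end{proof}

\begin{exa}\label{exa:hyp}
Let $X=(W=0)\subset\PP^{n+1}$ have degree $k$, with $2\le k\le n$; for instance $W=x_0^k+f$. Put $\iota=n+2-k$ and $\vartheta=-\nabla/\iota$. The unit generates the ambient connection and satisfies
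\[
\vartheta^{n+1}\cdot1=kQz^{-\iota}\prod_{a=1}^{k-1}(k\vartheta+a)\cdot1 .
\]
So $\Bcal_0$ has rank $k-1$. The component of the unit in $\Bcal_0$ has independent terms of orders $\iota a/k$, for $0<a<k$, and its other terms have order greater than $\iota$. Applying the operators
\[
z^{a-1}\prod_{0<b<a}(\nabla-\iota b/k)
\]
to it gives a basis of $\Bcal_0$ adapted to the $V$-filtration. The ambient part of $\Sp_0$ is therefore
\[
\Big\{\frac{a(n+2)}{k}-1\ :\ 0<a<k\Big\}.
\]
These are the numbers $\operatorname{age}(j_W^a)-1$, where $j_W$ is the grading element. They are the degrees of the narrow sectors of the state space in \cite{CK}, after the shift by $1$ used there. The primitive cohomology contributes $n/2$, which is the shifted degree of the broad sector. Consecutive narrow degrees differ by more than $1$, and every interval containing one of them gives equality in the ambient inequality.
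\end{exa}

\begin{exa}\label{exa:formal}
The Frobenius structure cannot be dropped. Take $n=2$, a basis $e_0,e_1,e_2$ with $De_i=ie_i$, and the anti-diagonal pairing. Put
\[
U=\begin{pmatrix}a&b&c\\1&a'&b\\0&1&a\end{pmatrix},\qquad a'=1-2a,\quad 2b=2aa'+a^2,\quad c=2ab-a^2a' .
\]
This operator is self-adjoint and satisfies \eqref{eq:fano}. Its component of degree $1$ satisfies hard Lefschetz. With $\vartheta=-\nabla$, the vector $e_0$ is cyclic and is annihilated by
\[
\vartheta^3-x(\vartheta^2+\vartheta+a).
\]
For $a=2/9$ this is the equation of the cubic surface, after shifting and rescaling $U$. For $a=-10/9$ the summand $\Bcal_0$ is still regular, with the same exponents modulo $\ZZ$. However, the component of $e_0$ in $\Bcal_0$ now has order $-2/3$. The spectrum thus contains a negative number, and semicontinuity fails.
\end{exa}

\begin{thebibliography}{99}
\small
\bibitem{BPS} S.~Bai, D.~Pomerleano, P.~Seidel, \emph{$P$-adic Gamma classes and overconvergent Frobenius structures for quantum connections}, preprint, 2025.
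\bibitem{Bo} M.~Boyarsky, \emph{$p$-adic gamma functions and Dwork cohomology}, Trans. Amer. Math. Soc. 257 (1980).
\bibitem{Ca} J.~W.~S.~Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. 14 (1976).
\bibitem{CKK} L.~F.~Cavenaghi, L.~Katzarkov, M.~Kontsevich, \emph{$9\frac12$ lectures in atom theory}, arXiv:2612.15096.
\bibitem{Ch} Z.~Chen, \emph{On the exponential type conjecture}, preprint, 2024.
\bibitem{CK} A.~Chiodo, E.~Kalashnikov, \emph{Mirror symmetry and automorphisms}, arXiv, July 2019.
\bibitem{CR} A.~Chiodo, Y.~Ruan, \emph{LG/CY correspondence: the state space isomorphism}, Adv. Math. 227 (2011).
\bibitem{CFK1} I.~Ciocan-Fontanine, B.~Kim, \emph{Wall-crossing in genus zero quasimap theory and mirror maps}, Algebr. Geom. 1 (2014).
\bibitem{CFK2} I.~Ciocan-Fontanine, B.~Kim, \emph{Big $I$-functions}, Adv. Stud. Pure Math. 69 (2016).
\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
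\bibitem{Dw} B.~Dwork, \emph{On the zeta function of a hypersurface}, Publ. Math. IH\'ES 12 (1962).
\bibitem{ES} G.~Ellingsrud, S.~A.~Str{\o}mme, \emph{On the Chow ring of a geometric quotient}, Ann. of Math. 130 (1989).
\bibitem{Gi} A.~Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160 (1998).
\bibitem{Ka} E.~Kalashnikov, \emph{Four-dimensional Fano quiver flag zero loci}, Proc. R. Soc. A 475 (2019).
\bibitem{Katz} N.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).
\bibitem{KKP} L.~Katzarkov, M.~Kontsevich, T.~Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem{KiKP} B.~Kim, A.~Kresch, T.~Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
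\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{Ma} S.~Martin, \emph{Symplectic quotients by a nonabelian group and by its maximal torus}, arXiv:math/0001002.
\bibitem{Maz} B.~Mazur, \emph{Frobenius and the Hodge filtration}, Bull. Amer. Math. Soc. 78 (1972).
\bibitem{NS} A.~N\'emethi, C.~Sabbah, \emph{Semicontinuity of the spectrum at infinity}, Abh. Math. Sem. Univ. Hamburg 69 (1999).
\bibitem{PS} D.~Pomerleano, P.~Seidel, \emph{The quantum connection and its Fourier--Laplace transform}, preprint, 2023.
\bibitem{PS2} D.~Pomerleano, P.~Seidel, \emph{The quantum connection and its mod $p$ reduction}, arXiv:2606.28256.
\bibitem{RS} T.~Reichelt, C.~Sevenheck, \emph{Non-affine Landau--Ginzburg models and intersection cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
\bibitem{Se} P.~Seidel, \emph{$P$-adic splittings of the quantum connection}, arXiv:2503.00500.
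\bibitem{St} J.~Steenbrink, \emph{Semicontinuity of the singularity spectrum}, Invent. Math. 79 (1985).
\bibitem{Va} A.~Varchenko, \emph{Semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Dokl. Akad. Nauk SSSR 270 (1983).
\bibitem{We} R.~Webb, \emph{The abelian/nonabelian correspondence for $I$-functions}, Int. Math. Res. Not. (2023).
\end{thebibliography}

\end{document}
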